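\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\Ls}{\mathscr{L}_s}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\fm}{\mathfrak{m}}
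\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Classification for the nonlocal Yamabe equation]{Classification of entire solutions of the nonlocal Yamabe equation in groups of Heisenberg type of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R03, 35R11, 35B53, 53C18}

\begin{abstract}
Let $0<s<1$. We prove that in all but finitely many groups of Heisenberg type every positive entire solution of the conformal fractional Yamabe equation $\Ls u=u^{\frac{Q+2s}{Q-2s}}$ is a translate and dilate of the standard bubble. No symmetry, decay or finite energy is assumed, and the group need not be of Iwasawa type. For these groups this answers a question of Garofalo, Loiudice and Vassilev.
\end{abstract}

\maketitle

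\section{Introduction}\label{S:intro}

At the root of the CR Yamabe problem lies a uniqueness theorem of Jerison and Lee \cite{JL}: the positive finite energy solutions of the critical equation for the sub-Laplacian of the Heisenberg group form a single orbit under translations and dilations. This paper concerns the corresponding statement for the nonlocal equation
\begin{equation}\label{main}
\Ls u=u^p,\qquad p=\frac{Q+2s}{Q-2s},\qquad 0<s<1,
\end{equation}
in a group of Heisenberg type $\bG$. We write $(z,t)\in\R^m\times\R^k$ for the logarithmic coordinates of $\bG$, and $Q=m+2k$ for its homogeneous dimension.

The operator $\Ls$ is the conformal fractional sub-Laplacian of \cite{BFM,FGMT,RT}. We need two facts about it, for which we refer to \cite{RT,GT1,GT2}. The first is the representation
\begin{equation}\label{riesz}
\Ls\varphi(g)=c(m,k,s)\int_{\bG}\frac{2\varphi(g)-\varphi(gh)-\varphi(gh^{-1})}{|h|^{Q+2s}}\,dh,\qquad |(z,t)|=(|z|^4+16|t|^2)^{1/4}.
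\end{equation}
The second is that, for a suitable $c_0>0$ and all $g\in\bG$, $a>0$, the \emph{bubble}
\begin{equation}\label{bubble}
B_{g,a}(h)=c_0\Big(\frac{a}{N(g^{-1}h,a)}\Big)^{\frac{Q-2s}4},\qquad N((z,t),a)=\Big(a+\frac{|z|^2}4\Big)^2+|t|^2,
\end{equation}
solves \eqref{main}. Garofalo, Loiudice and Vassilev \cite{GLV} asked whether there are other nontrivial nonnegative solutions. As a first step, they showed that those of finite energy decay like a bubble.

In $\R^n$ the analogous problem was settled by moving planes and spheres \cite{CLO,YYL}. A general group of Heisenberg type has neither the reflections nor the conformal inversion on which those methods depend. For $s=1$ the question goes back to Garofalo and Vassilev \cite{GV}. Finite energy solutions were classified in \cite{JL,IMV,Lin} for the complex, quaternionic and octonionic Heisenberg groups, that is, for the groups of Iwasawa type. The energy assumption was removed in the complex and quaternionic cases in \cite{CLMR,Li,LLM,LS}. In a general group of Heisenberg type the best Sobolev constant, its extremals and their nondegeneracy are known \cite{QY,ZY}.

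For $0<s<1$ most of the literature is about extremals. They were determined by Frank and Lieb \cite{FL} in the Heisenberg group and by Christ, Liu and Zhang \cite{CLZ1,CLZ2} in the other Iwasawa groups. Wang and Yang \cite{WY} found the best constant in every group of Heisenberg type. In the Heisenberg group, local rigidity of the bubbles is studied in \cite{LRSZ}, and a reflection argument for the associated integral equation is proposed in \cite{PV}. We know of no earlier classification of the solutions of \eqref{main} in any group which is not of Iwasawa type.

By an \emph{entire solution} of \eqref{main} we mean a locally bounded function $u\ge0$ such that $\int_\bG u(h)(1+|h|)^{-Q-2s}dh<\infty$ and $\int u\,\Ls\varphi=\int u^p\varphi$ for all $\varphi\in C_0^\infty(\bG)$. Nonnegative weak solutions in the energy space $\mathcal D^{s,2}(\bG)$ are bounded \cite[Proposition 2.1 and Section 4.1]{GLV}, so they are entire solutions. Our first result is the nondegeneracy of the bubbles.

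\begin{thrm}\label{t:nondeg}
For every $0<s<1$ there is $m_0(s)$ such that the following holds in every group of Heisenberg type with $m\ge m_0(s)$. Let $B$ be a bubble, and let $\phi$ be a distributional solution of $\Ls\phi=pB^{p-1}\phi$ with $\phi/B$ bounded. Then $\phi$ is a linear combination of the derivatives of $B$ with respect to the $m+k+1$ parameters in \eqref{bubble}.
\end{thrm}

The second and main result is the classification.

\begin{thrm}\label{t:main}
Let $0<s<1$, and let $\bG$ be a group of Heisenberg type with $m\ge m_0(s)$. If $u\not\equiv0$ is an entire solution of \eqref{main}, then $u=B_{g,a}$ for some $g\in\bG$ and $a>0$.
\end{thrm}

Up to isomorphism there are only finitely many groups of Heisenberg type with a given $m$, see \cite{Ka}. Thus, for each $s$, Theorem \ref{t:main} answers the question of \cite{GLV} in all but finitely many groups, with no restriction on the dimension of the center. Our proof does not cover the remaining groups. We have not computed $m_0(s)$, and the value given by the proof is not uniform as $s$ tends to $0$ or $1$.

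The proof takes place in the Damek--Ricci space $\bG\times(0,\infty)$ of \cite{DR}, to which we extend $u$ as in \cite{FGMT,RT}. In the spirit of Weinberger's $P$-function \cite{We}, we compose the extension with the inverse of its radial profile. This gives a function $W$ which is a polynomial when $u$ is a bubble. To every point we attach an osculating polynomial, and we measure how fast it moves. As in the arguments of Obata \cite{Ob} and Jerison and Lee, this defect is then bounded by a divergence. We obtain the vector field from the conservation laws of translations and dilations, corrected so that they vanish on bubbles. The correction is smaller by a factor $1/m$, up to powers of $k$, and $k$ grows at most like $\log m$. This is why the dimension must be large. The resulting Caccioppoli inequality, Proposition \ref{p:cacc}, is the main new ingredient. To avoid assumptions at infinity we adapt the scheme of isolation and defect quantization which J.~Li \cite{Li} and Li and Shi \cite{LS} introduced for $s=1$.

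The paper is organized as follows. Section \ref{S:prelim} contains the notation and the properties of the extension. In Section \ref{S:cacc} we establish the Caccioppoli inequality. Theorem \ref{t:nondeg} is proved in Section \ref{S:nondeg}, and Theorem \ref{t:main} in Section \ref{S:main}.

\section{Groups of Heisenberg type and the extension of a solution}\label{S:prelim}

We realize $\bG$ as $\R^m\times\R^k$, with identity $0$ and law $(z,t)(z',t')=(z+z',\,t_b+t_b'+\frac12\ip{J_bz}{z'})$. Here $J_1,\dots,J_k$ are skew matrices with $J_bJ_c+J_cJ_b=-2\delta_{bc}I$. The Radon--Hurwitz theorem gives $k\le2\log_2m+1$. The gauge in \eqref{riesz} satisfies the triangle inequality \cite{Cy}, and its balls are denoted by $\bB(g,r)$. The left-invariant fields $T_b=\p_{t_b}$ and $X_i=\p_{z_i}+\frac12\sum_b(J_bz)_iT_b$ satisfy $[X_i,X_j]=\sum_b(J_b)_{ji}T_b$. We identify $v\in\R^m$ with $\sum v_iX_i$ and put $\nabla_H=(X_1,\dots,X_m)$. Let $J_0=I$. A vector $\pi\in\R^{k+1}$ is identified with the matrix $\sum_{b=0}^k\pi_bJ_b$. A bar denotes transposition, so that $\bar\pi\pi=|\pi|^2I$. We set
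\[
\alpha=\frac{Q-2s}4,\quad\beta=\frac{Q+2s}4,\quad\gamma=\frac Q2+1,\quad\eta=\frac{1-s}2,\quad\mu=(1-2s)_+,\quad s'=\max\Big\{s,\frac23\Big\}.
\]
Throughout, $m$ is large in terms of $s$. The positive constants $C,c$ depend only on $s$, while $C_\bG,c_\bG$ may also depend on the group. We write $f\lesssim f'$ or $f=O^*(f')$ if $|f|\le Ck^Cf'$.

\subsection{The half-space}
Let $\bS=\bG\times(0,\infty)$, with last coordinate $a$, and put $\p_0=\p_a$, $\p_b=T_b$. Lengths and gradients refer to the metric in which $X_i$ and $\sqrt a\,\p_b$, $0\le b\le k$, are orthonormal. We use it to identify one-forms with vector fields; for instance $da/a$ is identified with $\p_a$. Integrals and divergences refer to Lebesgue measure. With $\Delta=\sum X_i^2+a\sum_{b\ge0}\p_b^2$ we have $\dv\nabla f=\Delta f+f_a$.

Let $\mathfrak s$ be the Lie algebra of the vector fields which generate left translations and the dilations $(z,t,a)\mapsto(rz,r^2t,r^2a)$. It is spanned by
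\[
T_b,\qquad \xi_v=v+\sum_{b\ge1}\ip z{J_bv}T_b\quad(v\in\R^m),\qquad Z=\tfrac12z+t\cdot T+a\p_a .
\]
We write $\xi\in\mathfrak s$ as $\xi=v+\vartheta\cdot T+\nu a\p_a$ and call $(v,\vartheta,\nu)$ its components. Here $\nu$ is constant, and
\begin{equation}\label{killing}
dv=\tfrac\nu2\,dz,\qquad\nabla_H\vartheta_b=J_bv,\qquad\p_c\vartheta_b=\nu\delta_{bc}.
\end{equation}
These fields preserve the measure with density $a^{-\gamma}$ and commute with $a\nabla$ and $a\p_a$. Hence they act on the solutions of
\begin{equation}\label{ext}
\dv(a^{1-\gamma}\nabla U)+\alpha\beta a^{-\gamma}U=0,\quad\text{equivalently}\quad\dv(a^{-s}\nabla V)=0,\quad V=a^{-\alpha}U .
\end{equation}
Since $\Delta N=\gamma N_a$ and $|\nabla N|^2=2NN_a$, the function $(a/N)^\alpha$ solves \eqref{ext}, and $a|\nabla\log(a/N)|^2=1$.

\subsection{The radial profile}
For $\Phi\ge1$ let $\Psi(\Phi)={}_2F_1(\alpha,\beta;\frac{m+k+1}2;1-\Phi)$. This function is positive by Euler's integral, $\Psi(1)=1$, and
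\begin{equation}\label{ode}
\Phi(\Phi-1)\Psi''+\big(\gamma\Phi-\tfrac{k+1}2\big)\Psi'+\alpha\beta\Psi=0 .
\end{equation}
A dot denotes $\Phi\,d/d\Phi$. We define
\[
\sg=-\dot\Psi/\Psi,\quad\ell=\alpha-\sg,\quad\theta=\dot\sg,\quad\omega=\theta/\sg,\quad\Xi=-\Psi\Psi',\quad\sigma=-4\Phi\Psi''/\Psi'=4(\sg+1-\omega).
\]

\begin{lemma}\label{l:ode}
\begin{itemize}
\item[(a)] We have $\alpha/2\le\sg\le\alpha$ and $|\dot\theta|\le\theta\le\ell$. Each further derivative of $\theta$ is $O(\ell)$.
\item[(b)] We have $\ell\le1+\alpha\Phi^{-1/2}$. If $\Phi\ge\alpha^2$, then $\ell\le C(\alpha^2/\Phi)^s$.
\item[(c)] We have $2\theta-\ell\ge-\mu/4-C(1+\ell^2)/m$.
\end{itemize}
\end{lemma}

\begin{proof}
We use a classical consequence of Gauss's continued fraction \cite[Theorem 1.5]{Ku}. If $0<\alpha,\beta\le c$, there is a probability measure $\mathfrak p$ on $[0,1]$ such that
\[
\frac{{}_2F_1(\alpha+1,\beta;c;x)}{{}_2F_1(\alpha,\beta;c;x)}=\int_0^1\frac{d\mathfrak p(r)}{1-rx},\qquad x<1.
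\]
The left-hand side equals $1+\frac x\alpha\frac d{dx}\log{}_2F_1(\alpha,\beta;c;x)$. Therefore $\ell=\alpha\int\varsigma\,d\mathfrak p$, where $\varsigma=\frac{1-r}{1-r+r\Phi}\in[0,1]$ and $\dot\varsigma=-\varsigma(1-\varsigma)$. Moreover $\sg(1)=\frac{2\alpha\beta}{m+k+1}\in[\frac\alpha2,\frac{2\alpha}3]$. This proves (a).

With $y=1/\Phi$ and $k'=\frac{k-1}2$, equation \eqref{ode} becomes
\begin{equation}\label{ricc}
(1-y)\theta=\ell(\ell+s)-y\,\sg(\sg-k').
\end{equation}
Hence $\ell^2\le\ell+\alpha^2y$ and $(\Phi^s\ell)^{\displaystyle\cdot}=\Phi^s(s\ell-\theta)\le\alpha^2\Phi^{s-1}$, which give (b).

Equation \eqref{ricc} also gives $y\le C\ell(\ell+1)/\alpha^2$. Differentiating it, we find
\[
\dot\theta=\ell(\ell+s)-\theta(2\ell+s+1)+y\big(\dot\theta-(2\sg-k')\theta\big),
\]
and the last term is $O(\ell^2(\ell+1)/\alpha)$. Let $f=2\theta-\ell+\mu/4+A(1+\ell^2)/\alpha$. If $A\ge3$, then $f(1)>0$. At a zero of $f$ we have $2\theta\le\ell$, and
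\[
\dot f\ge\ell\big(s-\tfrac12+\tfrac\mu2\big)+\frac A\alpha\big(2\ell^3-\tfrac12\ell^2+2\ell+\tfrac12\big)-\frac C\alpha\ell^2(\ell+1).
\]
This is positive if $A$ is a large constant. So $f>0$ everywhere.
\end{proof}

Let $U$ be a function on $\bS$ with values in $(0,1]$. We define functions on $\bS$ by
\begin{equation}\label{defW}
U=\Psi(\Phi),\quad W=4a\Phi,\quad\tau_b=\tfrac12T_bW,\quad\varrho=\tfrac12W_a,\quad\rho=1+\frac{|\nabla W|^2}{4W},\quad e=\varrho-\rho .
\end{equation}
Functions of $\Phi$ are from now on regarded as functions on $\bS$. One computes
\[
a|\nabla\Phi|^2=\Phi(\Phi-1-e),\qquad a^\gamma\dv(a^{1-\gamma}\nabla\Phi)=\gamma\Phi+\tfrac14(\Delta W-2\gamma\varrho).
\]
By \eqref{ode}, equation \eqref{ext} is thus equivalent to
\begin{equation}\label{eqW}
\Delta W=2\gamma\varrho-2(k+1)-\sigma e .
\end{equation}
Let $\mathbf x$ and $\mathbf q$ be the coordinate vectors of $\sqrt a\,\nabla\log W$ and $-\sqrt a\,\nabla\log V$ in the orthonormal frame:
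\[
\mathbf x=(x_H,x_t,x_0)=W^{-1}(\sqrt a\,\nabla_HW,\,2a\tau,\,2a\varrho),\qquad\mathbf q=\sg\,\mathbf x+(0,0,\ell).
\]
The last coordinate of $\mathbf q$ is $q=-aV_a/V=\ell+\sg x_0$.

\subsection{A preparatory result on the extension}
The number $I=\int B_{g,a}^{p+1}$ does not depend on $(g,a)$. For an entire solution $u\not\equiv0$ we define $U(g,a)=I^{-1}\int u\,B_{g,a}^p$.

\begin{prop}\label{p:ext}
\begin{itemize}
\item[(a)] We have
\begin{equation}\label{recip}
U(g,a)=I^{-1}\int u^pB_{g,a},\qquad u=u^p*K,\qquad K=c_\bG N(\cdot,0)^{-\alpha}.
\end{equation}
\item[(b)] The function $U$ solves \eqref{ext}, and
\begin{equation}\label{apriori}
0<U\le1,\qquad|\mathbf x|<4,\qquad q>c\,m\,\Phi^{-s'} .
\end{equation}
If $u=B_{0,1}$, then $W=N(g,1+a)$.
\item[(c)] Suppose $u\le A$ in $\bB(0,2)$, and put $\upsilon=V(0,1)$. Then $u$ is smooth in $\bB(0,1)$, with derivatives $O(\upsilon)$. In $\bB(0,1)\times(0,1]$ the functions $V$ and $W^{-\alpha}$ are comparable to $\upsilon$. There, $W$, $W_a$ and their iterated derivatives along $X_i$ and $a\p_a$ are $O(W)$. The constants depend on $A$, $\bG$, $s$ and the number of derivatives.
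\end{itemize}
\end{prop}

\begin{proof}
(a) If $\varphi$ and its horizontal derivatives up to order two are bounded by $(1+|h|)^{-Q-2s}$, then \eqref{riesz} gives $|\Ls\varphi|\le C_\bG(1+|h|)^{-Q-2s}$. By truncation, $B_{0,a}^p$ is an admissible test function. Let $M(a)$ be the mean of $u$ with respect to $B^p_{0,a}dh$. Scaling and Jensen's inequality give $M^p\le C_\bG a^{-s}M$, so $M(a)\to0$ as $a\to\infty$. Now let $\chi_r$ be a cut-off function at a large scale $r$. Again by \eqref{riesz},
\[
|\Ls((1-\chi_r)B_{g,a})|=O\big(r^{2s}(r+|h|)^{-Q-2s}\big).
\]
Testing with $\chi_rB_{g,a}$ gives the first identity in \eqref{recip} in the limit, since the error is $O(M(r^2))$. Next, $V(\cdot,a)$ is a constant multiple of the convolution of $u$ with an approximate identity. Letting $a\to0$, we get the second identity.

(b) By \eqref{recip}, $U$ is a positive superposition of translates of $(a/N)^\alpha$. So it solves \eqref{ext} and $\sqrt a\,|\nabla\log U|\le\alpha$. For the other bounds we may work at the point $(0,1)$. Let $B=B_{0,1}$, $f=u/B$, $d\fm=I^{-1}B^{p+1}dh$ and $\chi=(N_a/N)(\cdot,1)$. Then
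\[
U=\int f\,d\fm=\int f^pd\fm,\qquad qU=\alpha\int f^p\chi\,d\fm .
\]
Jensen's inequality gives $U\le1$. The gradient bound then reads $|\mathbf x-(0,0,1)|\le\alpha/\sg\le2$. Put $r=s/s'$ and $n=\alpha/s'=r/(p-1)$. H\"older's inequality, applied to $f=(f^p\chi)^{r/p}(f^p)^{(1-r)/p}\chi^{-r/p}$, yields
\[
q\,\|\chi^{-1}\|_{L^n(\fm)}\ge\alpha U^{1/n}\ge\alpha\Phi^{-s'}.
\]
Integrating first in $t$ and then in $z$, we find
\[
\frac{\int\chi^{-j}d\fm}{\int\chi^{1-j}d\fm}=\frac12\cdot\frac{Q-2j}{Q-2j-k}\cdot\frac{m+k-j}{m/2+k-j}\le C\qquad\text{for }1\le j\le\frac{3Q}8+1 .
\]
As $n\le3Q/8$, we get $\|\chi^{-1}\|_{L^n(\fm)}\le C$, and \eqref{apriori} follows.

Since the exponents of \eqref{ode} at infinity differ by $s$, for small $a/W$ we can write
\begin{equation}\label{F}
F(W,a):=a^{-\alpha}\Psi(W/4a)=W^{-\alpha}F_1(a/W)+a^sW^{-\beta}F_2(a/W)
\end{equation}
with $F_1,F_2$ analytic at $0$. The function $W=N(g,1+a)$ has $e=0$ and solves \eqref{eqW}. Thus $F(W,a)$ and the function $V$ of $B_{0,1}$ solve the same equation, vanish at infinity, and have proportional boundary values. By the maximum principle they are proportional. They agree at $(0,1)$, so they are equal. In particular $F_1(0)>0$, and $\Psi$ is comparable to $\Phi^{-\alpha}$ with constants depending on $\bG$.

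(c) The two formulas for $U$ show that $\int u(1+|h|)^{-Q-2s}$ and $\int u^p(1+|h|)^{2s-Q}$ are comparable to $\upsilon\le1$. Hence $u\ge c_\bG\upsilon$ in $\bB(0,2)$. Split the integral $u=u^p*K$ into a local part and a smooth tail. Since $u^p\le A^{p-1}u$ in $\bB(0,2)$, finitely many applications of Young's inequality give $u=O(\upsilon)$ in smaller balls. Convolution with $K$ maps bounded functions of compact support to H\"older continuous ones, and it commutes with left translations. Applying this to iterated differences shows that it raises local H\"older--Zygmund regularity by a fixed amount. Bootstrapping gives the bounds for $u$.

Both $V$ and $Y=-a^{1-s}V_a$ are convolutions, of $u$ and $u^p$ respectively, with multiples of approximate identities. So their derivatives in $g$ are $O(\upsilon)$. Integrating $Y_a=a^{-s}(\sum X_i^2+a\sum T_b^2)V$, and then $V_a=-a^{s-1}Y$, we obtain
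\begin{equation}\label{expand}
V=c_1u-c_2a^su^p+O(\upsilon a).
\end{equation}
The remainder keeps its size under $X_i$ and $a\p_a$, and $c_1,c_2$ do not depend on $u$. Define $W_0$ by $F_1(0)W_0^{-\alpha}=c_1u$. Then $F_2(0)W_0^{-\beta}=-c_2u^p$, because $\beta=p\alpha$ and the relation holds for a bubble. Hence $F(W,a)=F(W_0,a)+O(\upsilon a)$. As $\p\log F/\p\log W=-\sg$, we conclude that $\log W=\log W_0+O(a)$ for small $a$, with the same stability under differentiation. When $a$ is bounded below, it suffices to differentiate \eqref{recip}.
\end{proof}

By Fubini's theorem, the second identity in \eqref{recip} implies the first. So the proposition holds for every positive continuous solution of $u=u^p*K$. From now on this is what the word \emph{solution} means. Note that $U\le1$ gives the uniform tail bound
\begin{equation}\label{tail}
\int_{|h|>r}u^p(h)|h|^{2s-Q}dh\le C_\bG V(0,r^2)\le C_\bG r^{-2\alpha}.
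\end{equation}

\section{The Caccioppoli inequality}\label{S:cacc}

The computations of this section are pointwise until the very last step. They only use \eqref{ext} and \eqref{apriori}.

\subsection{The osculating polynomial}
Given $\mathbf c=(g_0,P,\kappa)\in\bG\times(0,\infty)\times\R$, consider the polynomial $W^{\mathbf c}=P\,N(g_0^{-1}g,a+\kappa/P)$. Write $g_0^{-1}g=(\zeta,\tau/P)$, and put $\rho=\kappa+P(a+|\zeta|^2/4)$ and $\pi=(\rho,\tau)$. Then
\begin{equation}\label{model}
W^{\mathbf c}=\frac{|\pi|^2}P,\quad\nabla_HW^{\mathbf c}=\pi\zeta,\quad\p_bW^{\mathbf c}=2\pi_b,\quad\nabla\pi_b=P\sm_b,\quad\text{where }\sm_b=\tfrac12J_b\zeta+a\p_b .
\end{equation}
Moreover $|\nabla W^{\mathbf c}|^2=4W^{\mathbf c}(\rho-\kappa)$ and $\Delta W^{\mathbf c}=2\gamma\rho-2(k+1)\kappa$. Bubbles correspond to $\kappa=1$.

For the function $W$ of \eqref{defW} we set
\[
\pi=(\rho,\tau),\qquad R=|\pi|\ge1,\qquad\zeta=\pi^{-1}\nabla_HW,\qquad P=R^2/W,\qquad L=W/R,
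\]
\[
x_\rho=2a\rho/W,\qquad x_R=2aR/W,\qquad x_e=2ae/W=x_0-x_\rho .
\]
At each point of $\bS$ exactly one $\mathbf c$ gives the model the same values of $W,\zeta,\pi$. It depends smoothly on the point, and
\begin{equation}\label{kappa}
\kappa-1=\tfrac12(x_0+x_\rho)\,e .
\end{equation}
If a quantity depends on the point and on $\mathbf c$, we denote by $\delta$ the part of its differential which is due to the variation of $\mathbf c$. Thus $\delta$ is a derivation, and
\[
\delta a=0,\qquad\delta W=2e\,da,\qquad\delta\zeta=d\zeta-dz,\qquad\delta\pi_b=d\pi_b-P\sm_b,\qquad\delta P=dP .
\]
Let $\sE=\delta(\pi\zeta)$. Let $E$ and $\cE$ be the $m\times m$ matrices obtained by restricting $\sE$ and $\delta\zeta$ to horizontal vectors. Matrices and vector-valued forms carry the Hilbert--Schmidt norm. We fix $\ep>0$ by $2\ep=\min\{s^2/2,\,1/s'-1\}$, and introduce the weights
\[
w=a^{-\gamma}\Xi=\frac{4\sg\,a^{-s}V^2}W,\qquad\la=\la_1+\la_2+\la_3,\qquad\la_1=x_R,\quad\la_2=|x_e|^{\frac2{1+s}},\quad\la_3=\frac1\Phi\Big(\frac\Phi{\alpha^2}\Big)^\mu .
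\]
The \emph{defect} of $U$ is
\[
\cN=|\delta\pi|^2+\rho P|\delta\zeta|^2+m^{\ep-1}RP|\cE|^2+\la\Big(|de|^2+(1+|\mathbf q|^2)\frac{e^2}a\Big).
\]
If $\cN=0$ on a connected open set, then $\mathbf c$ is constant there and $\kappa=1$. Solutions of \eqref{ext} are real analytic, so $u$ is then a bubble.

Let $Z_{g_0}\in\mathfrak s$ be the left translate of $Z$ by $g_0$. We consider the $\mathfrak s$-valued function
\[
\hat\xi=PZ_{g_0}-\tfrac12e\,x_t\cdot T .
\]
For $\xi\in\mathfrak s$ with components $(v,\vartheta,\nu)$ at a given point, let $|\xi|_*=\sqrt L|v|+|\vartheta|+L|\nu|$.

\begin{prop}\label{p:cacc}
Let $m\ge m_0(s)$ and let $u$ be a solution. For every $\xi_0\in\mathfrak s$ and $\chi\in C_0^\infty(\bG\times[0,\infty))$,
\[
\int_\bS\chi^2w\,\cN\le C_\bG\int_\bS|\nabla\chi|^2w\,\big(|\hat\xi-\xi_0|_*^2+e^2\big).
\]
\end{prop}

\subsection{Elementary estimates}
We call a quantity \emph{negligible} if it is $O^*(m^{-\ep/2}\cN)$. We write $f\approx f'$ if $f-f'$ is negligible. Put
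\[
\sn=mx_\rho+m^{-1}+\la^s,\qquad\sz=(\sn\la/a)^{1/2}|e|,\qquad\sD=de+\eta e\frac{da}a,\qquad\sG=\sD+\delta\rho .
\]
The definition of $\rho$ says that $2x_\rho=|\mathbf x|^2+\Phi^{-1}$. Together with \eqref{apriori} this gives
\begin{equation}\label{sizes}
x_\rho\le x_R,\qquad x_R+|x_e|\le C\sqrt{x_\rho}\le C,\qquad|\zeta|^2+a\le CL\rho/R,\qquad\frac{aP}W|\sm_b|\le Cx_R\sqrt{x_\rho/a}.
\end{equation}

\begin{lemma}\label{l:elem}
We have $\omega^2\le C\la\le C$ and
\begin{gather}
(1+\ell)(\omega+\sqrt{x_\rho})+\frac{(1+\ell)^2}m\le C\sn,\qquad(x_R+|x_e|)\frac{|e|}{\sqrt a}\le C\sz,\qquad\sz^2\le Cm^{-2\ep}\cN,\label{small}\\
\delta\rho=x_H\cdot\frac{\sE}{2\sqrt a}+x_t\cdot\delta\tau+x_0\sG+O(\sz).\label{drho}
\end{gather}
The matrix $E$ is symmetric, and
\begin{equation}\label{trE}
|\tr E|\lesssim(1+\ell)|e|+\sqrt a\,(|de|+|\delta\pi|).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l:ode}, $\omega\le2\ell/\alpha$. Hence $\omega^2\le C/\Phi\le C\la_1$ if $\Phi\le\alpha^2$, and $\omega^2\le C\la_3$ otherwise. Also $\la\le Cx_\rho^{s/2}$. The first bound in \eqref{small} follows from $\ell\le C(1+m\sqrt{x_\rho})$, and the second from $x_R^2+x_e^2\le C\la^{1+s}$. For the third we use $|\mathbf x|\le2(|\mathbf q|+\ell)/\alpha$ and the lower bound for $q$ in \eqref{apriori}:
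\[
x_\rho\le Cm^{-2}(1+|\mathbf q|^2)+C\Phi^{-1}\le Cm^{-1/s'}(1+|\mathbf q|^2).
\]
It follows that $\sn\le Cm^{-2\ep}(1+|\mathbf q|^2)$, as required.

Differentiate $4W(\rho-1)=|\pi\zeta|^2+4a(\varrho^2+|\tau|^2)$, and subtract the differential of the corresponding identity for $W^{\mathbf c}$. The result is
\[
4W\delta\rho+4(\rho-1)\delta W+4(\kappa-1)dW^{\mathbf c}=2\pi\zeta\cdot\sE+8a\big(\varrho(\delta\rho+de)+\tau\cdot\delta\tau\big)+8aeP\sm_0+4(\varrho^2-\rho^2)da .
\]
By \eqref{kappa}, \eqref{sizes} and \eqref{small}, this gives \eqref{drho}.

We have $Ev=v(\nabla_HW)-\pi v-\frac P2\sum_{b\ge0}\ip{J_b\zeta}vJ_b\zeta$, which is symmetric by the commutation relations. Finally, \eqref{eqW} gives
\[
\tr E+2a\Big(e_a+\sum_{b\ge0}\delta\pi_b(\p_b)\Big)=(2\gamma-\sigma)e+2(k+1)(\kappa-1),
\]
and $2\gamma-\sigma=4\ell+4\omega+2s-2$.
\end{proof}

In particular every term $O^*(\sz\sqrt\cN)$ is negligible. Two traces will occur repeatedly:
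\[
\mathsf A=\sum_{b\ge1}\delta\tau_b(T_b),\qquad\mathsf B=\sum_i\delta(P\zeta_i)(X_i).
\]
From $P\zeta=\bar\pi(\pi\zeta)/W$ we get
\begin{equation}\label{dPz}
\delta(P\zeta)=W^{-1}\big(\bar\pi\sE+\delta\bar\pi\,\pi\zeta-P\zeta\,\delta W\big).
\end{equation}
Since $\tr(\bar\pi E)=\rho\tr E$, it follows from \eqref{trE} that
\begin{equation}\label{B}
a|\mathsf B|\lesssim x_\rho\big((1+\ell)|e|+\sqrt a\,|de|\big)+\sqrt{ax_\rho}\,|\delta\pi| .
\end{equation}

\subsection{A potential for the conservation laws}
For $\xi\in\mathfrak s$ both $U$ and $\xi U$ solve \eqref{ext}. Hence the field $\cY_\xi=-2a^{1-\gamma}U^2\nabla(\xi\log U)$ is divergence free. In terms of $W$,
\begin{equation}\label{Y}
\cY_\xi=w\big(\nabla\varphi+(\omega-1)\varphi\nabla\log W-\omega\varphi\,\p_a\big),\qquad\varphi=\tfrac12(\xi W-\nu W).
\end{equation}
In this subsection $\mathbf c$ is fixed and all quantities are those of the model $W^{\mathbf c}$. We denote by $\cY^{\mathbf c}_\xi$ and $\varphi^{\mathbf c}$ the expressions \eqref{Y} for the model. Our aim is to write $\cY_\xi^{\mathbf c}$ as the divergence of a small bivector field.

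The divergence of a multivector field is the Euclidean one, taken in the last index. Thus $\dv\dv=0$, and for bivectors $\dv(f\Omega)=\Omega(df)+f\dv\Omega$, where
\[
(Y\wedge Y')(df)=(Y'f)Y-(Yf)Y',\qquad\dv(Y\wedge Y')=(\dv Y')Y-(\dv Y)Y'-[Y,Y'].
\]
For a constant skew matrix $A$ let $[A]=\frac12\sum A_{ij}X_i\wedge X_j$. Then $[A](df)=A\nabla_Hf$ and $\dv[A]=-\frac12\sum_b\tr(AJ_b)T_b$. In particular $\dv[J_b]=\frac m2T_b$.

A function $h(\Phi)$ has \emph{order} $r$ if $|(\Phi\p_\Phi)^jh|\lesssim m^{r+j}\Xi$ for each fixed $j$. By Lemma \ref{l:ode}, $\Xi$ has order $0$ and $\dot\Xi\le-\alpha\Xi$. Consequently:
\begin{equation}\label{solve}
\text{if $H$ has order $0$ and $0\le j\le k+2$, then $\dot h+jh=H$ has a solution of order $-1$,}
\end{equation}
namely $h(\Phi)=-\int_1^\infty r^{j-1}H(r\Phi)\,dr$. A \emph{monomial of order $r$} is the product of $a^{-\gamma}R\,h(\Phi)$, with $h$ of order $r$, and of at most $C$ factors from the lists
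\begin{align*}
\text{scalar factors:}&\quad\pi_b/R,\quad a/L,\quad\ip{A\zeta}\zeta/L,\quad\ip{A\zeta}v/L,\quad\vartheta_b/L,\quad\nu;\\
\text{wedge factors:}&\quad A\zeta,\quad Av,\quad LT_b,\quad a\p_a,\quad L[J_b\bar J_c]\quad(0\le b,c\le k,\ b\ne c).
\end{align*}
Here $A$ stands for a product of at most $C$ of the orthogonal matrices $J_b$ and $\pi/R$. Exactly one factor must involve the components $v,\vartheta,\nu$ of $\xi$. A \emph{symbol of order $r$} is a sum of $O^*(1)$ such monomials.

By \eqref{killing} and \eqref{model}, the divergence of a symbol of order $r$ is a symbol of order $r+1$. The extra factor $m$ has only two sources. The first is a derivative of $a^{-\gamma}h$; this deletes a wedge factor or turns $L[A]$ into $A\pi\zeta/R$. The second is a trace in $\dv(A\zeta)$, $\dv(Av)$ or $\dv[A]$; this deletes a wedge factor or turns $L[A]$ into $LT_b$. In particular, a new wedge factor $Av$ can only appear in the terms of order $r$.

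We call a bivector symbol \emph{tame} if, apart from a symbol of order $-2$, each of its monomials with a wedge factor $Av$ is a multiple of $J_bv\wedge Y$, where $Y$ is one of $J_c\zeta$, $J_c\pi\zeta/R$, $LT_c$, $a\p_a$. The matrix $J_0$ is allowed here.

\begin{lemma}\label{l:pot}
Let $h_0$ be the solution of $\dot h_0=2\Phi\omega\Xi$ which vanishes at infinity. There are a function $h_*$ of order $0$ and a tame bivector symbol $\Omega_\xi$ of order $-1$ such that
\begin{equation}\label{pot}
\cY^{\mathbf c}_\xi=\dv\big(\Omega_\xi+a^{-\gamma}h_0\,\xi\wedge a\p_a\big)+(\kappa-1)a^{-\gamma}h_*\,\xi .
\end{equation}
\end{lemma}

\begin{proof}
All the factors of a monomial are covariant under translations and dilations. So we may assume $g_0=0$ and $P=1$, that is, $\zeta=z$, $\tau=t$ and $L=R$. We write $\fD\Omega=a^\gamma\dv(a^{-\gamma}\Omega)$. Since $\xi\log\Phi=2\varphi/W$ and $[\xi,\nabla W]=2\nabla\varphi$,
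\begin{align}
\fD(h\,\xi\wedge\nabla W)&=-2h\nabla\varphi-2\dot h\varphi\nabla\log W+\big(2(\dot h+h)\rho-(4\dot h+2(k+1)h)\kappa\big)\xi,\label{D1}\\
\fD(h\,\xi\wedge a\p_a)&=-\frac{\dot h}{2\Phi}\varphi\,\p_a+\Big(\frac{\dot h}{2\Phi}\rho-\dot h-(\gamma-1)h\Big)\xi .\notag
\end{align}
Use \eqref{solve} to solve $2\dot h_1=(1-\omega)\Xi$. Put $H=\Xi+2h_1$, $h_*=(1-2\omega)\Xi+2kh_1$ and $\mathbf Y_\xi=\nabla\varphi-(\rho-\kappa)\xi$. Then
\begin{equation}\label{rest}
a^\gamma\cY^{\mathbf c}_\xi-\fD\big(h_1\xi\wedge\nabla W+h_0\xi\wedge a\p_a\big)=H\mathbf Y_\xi+\big(\kappa h_*+\dot h_0+(\gamma-1)h_0\big)\xi .
\end{equation}

We now find a potential for $H\mathbf Y_\xi$. For $0\le b\le k$ let
\[
\Theta_b=\sum_{0\le c\le k,\ c\ne b}\pi_c\big([J_b\bar J_c]+a\,\p_b\wedge\p_c\big).
\]
The bivector in parentheses maps $d\pi_c$ to $\sm_b$ and $d\pi_b$ to $-\sm_c$. Also $\Theta_b(dW)=2W\sm_b-\pi_b\nabla W$. The field $\mathbf n_b=\Theta_b(da/a)$ equals $\rho T_b$ if $b\ge1$, and $-t\cdot T$ if $b=0$. Hence
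\begin{equation}\label{D2}
\fD(h\Theta_b)=(2\dot h+kh)\sm_b-\dot h\,\pi_b\nabla\log W-(\dot h+kh)\mathbf n_b+h\,\mathbf r_b,
\end{equation}
where $\mathbf r_0=0$ and $\mathbf r_b=\frac12\sum_{c,d\ge1}\tr(J_bJ_cJ_d)t_cT_d$ for $b\ge1$. The traces here are antisymmetric in $b,c,d$ and bounded by $m$.

We will also use the following remark. Suppose that $\Gamma=T_b\wedge v$ with $v$ constant, or that $\Gamma=f(z)T_b\wedge T_c$. Then $\dv\Gamma=0$ and $\Gamma(da)=0$, so
\begin{equation}\label{D3}
\fD(hW\Gamma)=(\dot h+h)\,\Gamma(dW).
\end{equation}
By \eqref{solve} and \eqref{D3}, the terms containing $\mathbf r_b$ below have potentials of order $-1$.

\emph{The case $\xi=T_b$.} Here $\varphi=t_b$. Let $\mathcal K_b=\Theta_b-\frac12T_b\wedge\nabla W$. By \eqref{D1} and \eqref{D2},
\[
\fD(h\mathcal K_b)=(2\dot h+(k+1)h)\mathbf Y_{T_b}+h\,\mathbf r_b .
\]

\emph{The case $\xi=Z$.} Here $\varphi=W/2-\kappa\rho$. One checks that $\mathbf Y_Z=\sum t_b\mathbf Y_{T_b}=\sum\mathcal K_b(dt_b)$ and $\sum t_b\mathbf r_b=0$. Therefore
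\[
\fD\Big(h\sum t_b\mathcal K_b\Big)=(2\dot h+(k+2)h)\mathbf Y_Z .
\]

\emph{The case $\xi=\xi_v$.} Put $l_b=\ip z{J_bv}$ for $0\le b\le k$. Then $\varphi=\frac12\sum l_b\pi_b$, $\nabla\varphi=\frac12\sum l_b\sm_b+\frac12\pi v$ and $\sum\Theta_b(dl_b)=-k\pi v$. For $\mathcal K=\frac12\sum l_b\Theta_b-\frac12\xi\wedge\nabla W$ we obtain
\[
\fD(h\mathcal K)=(2\dot h+(k+1)h)\mathbf Y_\xi+(\dot h+kh)\Big(\rho\xi-\pi v-\tfrac12\sum l_b\mathbf n_b\Big)+\frac h2\sum l_b\mathbf r_b .
\]
The field in large parentheses is $\Gamma(dW)$, with
\[
\Gamma=\tfrac12\sum_{b\ge1}T_b\wedge J_bv+\tfrac18\sum_{b,c\ge1,\ b\ne c}\ip z{J_cJ_bv}\,T_b\wedge T_c,
\]
so \eqref{D3} applies to it.

In each case \eqref{solve} now provides a potential of order $-1$. A general $\xi$, with components $(v,\vartheta,\nu)$, equals $\nu Z+\xi_{\tilde v}+\tilde\vartheta\cdot T$, where $\tilde v=v-\nu z/2$ and $\tilde\vartheta_b=\vartheta_b-\nu t_b-\ip z{J_bv}$. Substituting, we obtain a symbol of order $-1$. It is tame, since $v$ enters as a wedge factor only through $v\wedge\nabla W$ and $T_b\wedge J_bv$.

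Finally, take $\kappa=1$. Then $\cY^{\mathbf c}_\xi$ is divergence free. By \eqref{rest}, every $\xi\in\mathfrak s$ annihilates $h_*+\dot h_0+(\gamma-1)h_0$. This function vanishes at infinity, so it is zero. The last term of \eqref{rest} is thus $(\kappa-1)h_*\xi$.
\end{proof}

The potential needs two corrections. First, the defect controls central derivatives only with the weight $a$, so we must remove the wedge factors $T_b$. We do this by the algebraic device which underlies Rumin's complex \cite{Ru}. Second, the main term below will control only $\rho P|\cE|^2$, whereas the potential produces errors of size $m^{-1}RP|\cE|^2$. We add a divergence free bivector which dominates them.

\begin{lemma}\label{l:gauge}
In \eqref{pot} one can replace $\Omega_\xi$ by a symbol without wedge factors $LT_b$, of the form
\begin{equation}\label{Omega}
\Omega_\xi=m^{\ep-1}wR^{-1}\,\pi v\wedge\pi\zeta+\Omega'+\Omega''.
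\end{equation}
Here $\Omega''$ is tame of order $-1$. The symbol $\Omega'$ has order $\ep-1$, its wedge factors are among $\pi v/R$, $\pi\zeta/R$, $\zeta$, and its monomials with the wedge factor $\pi v/R$ carry a scalar factor of size $O(\rho/R)$.
\end{lemma}

\begin{proof}
We may add to $\Omega_\xi$ the divergence of any trivector. We first add
\[
\dv\big(m^{\ep-2}wR^{-1}\,\pi v\wedge\pi\zeta\wedge\zeta\big).
\]
The trace $\dv\zeta=m$ gives the first term of \eqref{Omega}. The trace $\tr\pi=m\rho$ and the derivative of $w$ give $\Omega'$; recall that $|\zeta|^2/L\le C\rho/R$. The other terms have order $\ep-2$. Since $\pi^2=2\rho\pi-R^2$, their wedge factors are combinations of $J_bv$, $J_b\zeta$ and $LT_b$. So they are tame.

Now let $Y$ be $T_c$ or $\p_a$. Up to sign, $\dv(\frac2mf[J_b]\wedge Y)$ is $fT_b\wedge Y$ plus multiples of $J_b\nabla_Hf\wedge Y$ and $(Yf)[J_b]$. Using trivector symbols of order $-2$ we can therefore remove all components $T_b\wedge T_c$ and $T_b\wedge\p_a$. What remains to be removed has the form $\sum_bT_b\wedge y_b$, with $y_b$ horizontal. By the commutation relations, the nonhorizontal part of $\dv\sum_c[J_c]\wedge y_c'$ is, up to sign,
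\[
\sum_bT_b\wedge\Big(\frac m2y_b'+\sum_cJ_cJ_by_c'\Big).
\]
The field in parentheses equals $y_b$ if
\[
y_b'=\frac2{m-4}\Big(y_b+\frac2{m+2k-4}J_b\sum_cJ_cy_c\Big).
\]
The trivector again has order $-2$, so its divergence has order $-1$. In both steps new wedge factors $Av$ occur only in terms of order $-2$. In the terms of higher order, an old factor $J_bv$ can only be paired with $J_c\pi\zeta/R$. So tameness is preserved.
\end{proof}

\subsection{Conservation laws which vanish on bubbles}
We now let $\mathbf c$ depend on the point again. For fixed $\xi\in\mathfrak s$ the field
\[
\cT_\xi=\cY_\xi-\dv\big(\Omega_\xi+a^{-\gamma}h_0\,\xi\wedge a\p_a\big)
\]
is divergence free. Let $\dv^\delta$ denote the part of a divergence which is due to the variation of $\mathbf c$. The components of $\xi$ do not depend on $\mathbf c$. We have $\varphi=\varphi^{\mathbf c}+\nu ae$, with $\varphi^{\mathbf c}=\frac12v\cdot\pi\zeta+\vartheta\cdot\tau+\nu(a\rho-W/2)$. Therefore \eqref{Y} and \eqref{pot} give
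\begin{align}
w^{-1}\cT_\xi={}&\tfrac12v\cdot\sE+\vartheta\cdot\delta\tau+\nu a(\delta\rho+de)-w^{-1}\dv^\delta\Omega_\xi\notag\\
&+\nu ae\big((\omega-1)\nabla\log W-\omega\p_a\big)+(\omega-1)x_e\varphi^{\mathbf c}\p_a+(\kappa-1)\frac{h_*}\Xi\,\xi\label{T}\\
&-\omega e\,(v+\vartheta\cdot T).\notag
\end{align}
Next we substitute the function $\hat\xi$ for $\xi$. Since $\cT_\xi$ is linear in $\xi$ and divergence free, $\dv\cT_{\hat\xi}$ is obtained as follows. Replace $v,\vartheta,\nu$ in $\cT_\xi$ by the components $v',\vartheta',\nu'$ of the $\mathfrak s$-valued one-form $d\hat\xi$, and evaluate these forms on the vector which they multiply. The components of $PZ_{g_0}$ are $(P\zeta/2,\tau,P)$, so
\begin{equation}\label{primes}
\begin{gathered}
v'=\tfrac12\delta(P\zeta),\qquad a\nu'=a\,\delta P=x_\rho\delta\rho+x_t\cdot\delta\tau+O(x_R\sz),\\
\vartheta'=\delta\tau-\tfrac12d(ex_t)=(1-\tfrac12x_e)\delta\tau-\tfrac12x_t\sD+O^*(\sz).
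\end{gathered}
\end{equation}
In particular $|\vartheta'|+L|\nu'|\lesssim\sqrt\cN$.

\begin{lemma}\label{l:Omega}
The contribution of $-w^{-1}\dv^\delta\Omega_\xi$ to $w^{-1}\dv\cT_{\hat\xi}$ is $\approx\frac12m^{\ep-1}RP|\cE|^2$.
\end{lemma}

\begin{proof}
Let $S=(\cN/RP)^{1/2}$. By \eqref{sizes} and \eqref{small}, the one-forms
\[
\delta\pi_b/R,\qquad\delta W/W,\qquad\ip{A\zeta}{\delta\zeta}/L,\qquad\vartheta_b'/(PL),\qquad\nu'/P
\]
have length $\lesssim S/\sqrt L$. If $Y$ is $A\zeta$ or $a\p_a$, then $|Y|\le C\sqrt{L\rho/R}$. So these forms are $\lesssim S$ on $Y$, and $|\delta\zeta(Y)|\le CS\sqrt L$. Also $v'=\frac P2\delta\zeta+\frac12\zeta\nu'$. The form $\delta h=\dot h\,\delta W/W$ vanishes on horizontal vectors and equals $\dot hx_e$ on $a\p_a$.

Consider a monomial of order $r$ with no factor $LT_b$. By the Leibniz rule, its contribution is bounded by $O^*(m^rRP)$ times a sum of terms
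\begin{equation}\label{list}
S^2,\qquad S\,m|x_e|,\qquad S|\tr A\cE|,\qquad|\cE|^2,\qquad|\tr A\cE|\,|\tr A'\cE|,\qquad|\tr A\cE|\,m|x_e| .
\end{equation}
A trace $\tr A\cE$ arises only from a wedge factor $A\zeta$ on which $\delta$ falls, or from a wedge factor $Av$. Thus the last two terms occur only for multiples of $Av\wedge A'\zeta$ and of $Av\wedge a\p_a$, respectively. The term $|\cE|^2$ occurs only for multiples of $L[A]$, or when $\delta$ falls on the second factor of $Av\wedge A'\zeta$.

By the definition of $\cN$ we always have
\[
|\cE|^2\le m^{1-\ep}S^2,\qquad|\tr A\cE|\le m^{1-\ep/2}S .
\]
Better bounds hold for $A=J_b$ and $A=J_b\pi/R$. Indeed $|\pi\cE-E|\le|\zeta||\delta\pi|$, and the matrix $\pi\cE-E$ has rank at most $k+1$. For these $A$ the symmetric part of $A\bar\pi$ is a scalar matrix. Hence $R|\tr A\cE|\lesssim|\tr E|+|\zeta||\delta\pi|$. Now $P/R=x_R/2a$ and $RPx_e^2=x_R^3e^2/2a$. So \eqref{trE} and \eqref{small} give
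\[
RP\big(|\tr A\cE|^2+m^2x_e^2\big)\lesssim m\sz^2+\cN,\qquad\text{that is,}\qquad|\tr A\cE|+m|x_e|\lesssim m^{1/2-\ep}S .
\]

It follows that all terms \eqref{list} give negligible contributions for monomials of order $-2$. By tameness the same holds for $\Omega''$. It also holds for $\Omega'$: there all traces are of the better kind, and $|\cE|^2$ comes with a factor $\rho/R$. For the first term of \eqref{Omega} the only contribution which is not negligible is
\[
\tfrac12m^{\ep-1}PR^{-1}\tr(\pi\cE\pi\cE).
\]
Since $E$ is symmetric, $\tr(\pi\cE\pi\cE)=R^2|\cE|^2+O(|\zeta|^2|\delta\pi|^2)$. This proves the lemma.
\end{proof}

\begin{lemma}\label{l:T}
Let $G_b$ be the horizontal part of $\delta\tau_b$, and let $\cJ_0=-\frac2mw\,\omega e\sum_{b\ge1}J_bG_b$. Then
\[
w^{-1}\dv(\cT_{\hat\xi}+\cJ_0)\approx\tfrac12\ip{v'}\sE+\ip{\vartheta'}{\delta\tau}+\ip{a\nu'}\sG+\tfrac12m^{\ep-1}RP|\cE|^2 .
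\]
\end{lemma}

\begin{proof}
We have $a|\nu'|\lesssim x_R\sqrt\cN$. So the first line of \eqref{T} gives the right-hand side, and the first term of the second line is negligible. After the substitution \eqref{primes}, $\varphi^{\mathbf c}$ becomes a one-form of length $\lesssim R\sqrt\cN$. As $R|x_e|/\sqrt a=x_R|e|/\sqrt a\le C\sz$, the second term is negligible too. The remaining terms contribute
\[
(\kappa-1)\frac{h_*}\Xi\Big(\tfrac12\mathsf B+\sum\vartheta_b'(T_b)+a\nu'(\p_a)\Big)-\omega e\Big(\tfrac12\mathsf B+\sum\vartheta'_b(T_b)\Big).
\]
By \eqref{B} and \eqref{small}, $(\omega+\sqrt{x_\rho})|e\mathsf B|\lesssim\sz\sqrt\cN$. Also $|\kappa-1|/\sqrt a\le C\sz$, $|\vartheta'-\delta\tau|\lesssim\sqrt{\la\cN}$ and $\omega^2\le C\sn$. So this contribution is $\approx-\omega e\mathsf A$.

This last term is cancelled by $\cJ_0$. From $\dv(J_b\nabla_Hf)=-\frac m2T_bf$ we get $\dv\sum J_bG_b=-\frac m2\mathsf A+\frac k2\mathsf B$. By Lemma \ref{l:ode}(a) and $\omega^2\le C\la$,
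\[
\frac{|\nabla_H(w\omega e)|}{mw}\le C\omega\Big(\frac{|de|}m+\sqrt{\frac{x_\rho}a}\,|e|\Big)\le C\Big(\frac{\sqrt\cN}m+\sz\Big).
\]
Hence $w^{-1}\dv\cJ_0\approx\omega e\mathsf A$.
\end{proof}

\subsection{The equation for \texorpdfstring{$e$}{e}}
It remains to control $e$. Put $\mathcal U=\eta^2+2\theta-\ell+sq$. Since $q>0$, Lemma \ref{l:ode} and \eqref{small} give
\begin{equation}\label{U}
\mathcal U\ge\tfrac14\min\{s,1-s\}^2-C\sn\qquad\text{and}\qquad\mathcal U\ge\eta^2-\ell .
\end{equation}

\begin{lemma}\label{l:e}
We have
\[
\frac aw\dv(w\sG)=-(1-\eta)\,a\sD(\p_a)+\mathcal Ue+O^*\big(\sqrt a\,|\delta\pi|+\sqrt{a\sn}\,|de|+\sn|e|\big).
\]
\end{lemma}

\begin{proof}
Let $w_1=a^{-\gamma}\Psi'^2=w\sg/\Phi$, so that $\nabla\log w_1=-\frac\sigma2\nabla\log\Phi-\gamma\p_a$. We differentiate \eqref{eqW} in $a$, using
\[
\rho_a=\ip{\nabla\log W}{\nabla\varrho}+\frac{\varrho^2+|\tau|^2}W-\frac{\varrho|\mathbf x|^2}{2a}.
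\]
This gives
\[
w_1^{-1}\dv(w_1\nabla\varrho)=-\sum T_b\tau_b+\frac\sigma2\Big(\frac{\varrho^2+|\tau|^2}W-\frac{\varrho|\mathbf x|^2}{2a}\Big)+\frac{\dot\sigma(1-x_0)}{2a}\,e .
\]
On the other hand,
\[
w_1^{-1}\dv(w_1P\sm_0)=-kP+\tfrac12\mathsf B+a\,\delta P(\p_a)+\frac\sigma2\Big(P(1-x_0)-\frac{\rho|x_H|^2}{2a}\Big).
\]
Since $\nabla\varrho-P\sm_0=de+\delta\rho$, subtraction yields
\[
\frac a{w_1}\dv\big(w_1(de+\delta\rho)\big)=\mathcal Ve-a\mathsf A-\frac a2\mathsf B-a^2\delta P(\p_a),
\]
where, by Lemma \ref{l:ode} and \eqref{small},
\[
\mathcal V=\frac{\dot\sigma}2(1-x_0)+\frac\sigma4\big((x_0+x_\rho)(1-x_0)-|x_H|^2\big)=2\theta-\ell+q+O(\sn).
\]
By \eqref{B}, the three terms after $\mathcal Ve$ are within the stated error. Next,
\[
\nabla\log(w/w_1)=-\p_a+O\big((\omega+\sqrt{x_\rho})/\sqrt a\big),\qquad a\p_a\log w=-s-2q+O(\omega+\sqrt{x_\rho}).
\]
Up to the stated error, $\frac aw\dv(w\sG)$ therefore equals
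\[
(2\theta-\ell+q)e-ae_a+\eta\big(ae_a-(s+2q)e\big)=-(1-\eta)(ae_a+\eta e)+\mathcal Ue.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:coerc}
We have
\begin{equation}\label{xrho}
w^{-1}\dv(wx_\rho e\,\sG)\ge\ip{x_\rho\sD+x_e\delta\rho}\sG-\text{negligible terms}.
\end{equation}
Moreover, there are $c_3,c_4>0$, depending only on $s$, such that the field
\[
\cJ_1=w(\la_1+\la_2+c_3\la_3)e\,\sG+c_4w\la e^2\nabla\log V
\]
satisfies
\[
w^{-1}\dv\cJ_1\ge c\la\Big(|de|^2+(1+|\mathbf q|^2)\frac{e^2}a\Big)-C|\delta\pi|^2-\text{negligible terms}.
\]
\end{lemma}

\begin{proof}
Up to errors $O(\sqrt\la\,\sz)$, we have by \eqref{sizes}
\begin{align*}
d(x_\rho e)&=x_\rho\big(\sD+(1-\eta)e\,\tfrac{da}a\big)+x_e\delta\rho,&
d(\la_2e)&=\la_2\big(\tfrac{3+s}{1+s}\sD+(1-\eta)e\,\tfrac{da}a\big),\\
d(\la_1e)&=\la_1\big(\sD+(1-\eta)e\,\tfrac{da}a\big)+x_e\delta R,&
d(\la_3e)&=\la_3\big(\sD+(1-\eta-\mu)e\,\tfrac{da}a\big).
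\end{align*}
When we combine these with Lemma \ref{l:e}, the terms $(1-\eta)e\sD(\p_a)$ cancel. All errors are $O^*(\sz\sqrt\cN)$, because $\la|e|/\sqrt a\le C\sz$ and $\sqrt\la\,|\sG|\le C\sqrt\cN$. With \eqref{U} this proves \eqref{xrho}.

Let $\mathcal H=|\sD|^2+e^2/a$, which is comparable to $|de|^2+e^2/a$. Modulo negligible terms and terms bounded by $C|\delta\pi|(\sqrt{\la\mathcal H}+|\delta\pi|)$, we obtain
\begin{align*}
w^{-1}\dv(w\la_ie\,\sG)&\ge c\la_i\mathcal H\qquad(i=1,2),\\
w^{-1}\dv(w\la_3e\,\sG)&=\la_3\big(|\sD|^2-\mu e\sD(\p_a)+\mathcal Ue^2/a\big).
\end{align*}
Let $\ell_0=\frac12(\eta^2-\mu^2/4)>0$. Where $\ell\le\ell_0$, the last expression is at least $c\la_3\mathcal H$, by the second bound in \eqref{U}. Where $\ell\ge\ell_0$, Lemma \ref{l:ode}(b) gives $\Phi\le C\alpha^2$. There $\la_3\le C\la_1$, and the expression is at least $-C\la_1\mathcal H-C\sz^2$. So for small $c_3$ the first part of $\cJ_1$ contributes at least $c\la\mathcal H-C|\delta\pi|^2$.

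For the second part we use $\dv(a^{-s}V\nabla V)=a^{-s}|\nabla V|^2$ and $w=4\sg a^{-s}V^2/W$. They give
\begin{align*}
w^{-1}\dv(w\la e^2\nabla\log V)&\ge\la|\mathbf q|^2\frac{e^2}a-C\frac{|\mathbf q||e|}{\sqrt a}\big(\la\sqrt{\mathcal H}+|x_e||\delta\pi|\big)\\
&\ge\frac\la2|\mathbf q|^2\frac{e^2}a-C\la\mathcal H-C|\delta\pi|^2 .
\end{align*}
It remains to take $c_4$ small.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{p:cacc}}
For a small constant $c_5$ let
\[
\cJ=\cT_{\hat\xi-\xi_0}+\cJ_0+\tfrac12wx_\rho e\,\sG+c_5\cJ_1 .
\]
Put $\mathsf Y=\sE/(2\sqrt a)$. We combine Lemma \ref{l:T} and \eqref{xrho}, and insert \eqref{dPz}, \eqref{primes} and $\sD=\sG-\delta\rho$. Up to negligible terms, the first three summands of $\cJ$ contribute to $2w^{-1}\dv\cJ$ at least
\begin{multline*}
m^{\ep-1}RP|\cE|^2+x_\rho\big(|\mathsf Y|^2+|\sG|^2\big)+(2-x_e)|\delta\tau|^2+\ip{\delta\rho}{x_H\cdot\mathsf Y+x_t\cdot\delta\tau+x_0\sG}\\
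-\sum_{b\ge1}\ip{\delta\tau_b}{J_bx_H\cdot\mathsf Y}+\ip{x_t\cdot\delta\tau}\sG .
\end{multline*}
By \eqref{drho} the fourth term is $\approx|\delta\rho|^2$. Since $|\mathbf x|^2\le2x_\rho$, we have $2-x_e\ge2-x_0+\frac12x_0^2\ge\frac32$. For the same reason the second line is bounded in absolute value by
\[
\sqrt{2x_\rho}\,|\delta\tau|\big(|\mathsf Y|^2+|\sG|^2\big)^{1/2}\le\tfrac12x_\rho\big(|\mathsf Y|^2+|\sG|^2\big)+|\delta\tau|^2 .
\]
Finally, $\pi\,\delta\zeta=\sE-\delta\pi\,\zeta$ gives $\rho P|\delta\zeta|^2\le4x_\rho|\mathsf Y|^2+8|\delta\pi|^2$. We fix $c_5$ small, depending only on $s$. Then Lemma \ref{l:coerc} yields
\[
w^{-1}\dv\cJ\ge\big(c-Ck^Cm^{-\ep/2}\big)\cN .
\]
As $k\le2\log_2m+1$, there is $m_0(s)$ such that
\begin{equation}\label{divJ}
\dv\cJ\ge c\,w\,\cN\qquad\text{for }m\ge m_0(s).
\end{equation}

Now $\sE(\p_b)=2G_b$ for $b\ge1$, and $\sE(\p_a)$ is twice the horizontal part of $\delta\rho+de$. Therefore $|\sE|^2\le C_\bG L\cN$. Inspecting \eqref{T} term by term, with \eqref{small}, $\omega^2\le C\la$ and the bounds in the proof of Lemma \ref{l:Omega}, we find $|\cT_\xi|\le C_\bG w|\xi|_*\sqrt\cN$. Hence
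\begin{equation}\label{sizeJ}
|\cJ|\le C_\bG\,w\,\big(|\hat\xi-\xi_0|_*+|e|\big)\sqrt\cN .
\end{equation}

We now use the boundary behavior of $U$. By Proposition \ref{p:ext}(c), the quantities $e$, $ae_a$, $\nabla_He$, $T_be$, $\pi$, $\zeta$, and the first derivatives of $\pi$ and $\zeta$, are locally bounded up to $a=0$. Also $w=O(a^{-s})$ and $\la=O(a^{1-\mu})$. By \eqref{T}, the coefficient of $\p_a$ in $\cJ$ is therefore $O(a^{1-\mu-s})$, and $1-\mu-s=\min\{s,1-s\}>0$. From \eqref{divJ} and \eqref{sizeJ},
\[
\dv(\chi^2\cJ)\ge\tfrac c2\chi^2w\cN-C_\bG|\nabla\chi|^2w\big(|\hat\xi-\xi_0|_*^2+e^2\big).
\]
We integrate over $\{a>a_0\}$ and let $a_0\to0$. This proves Proposition \ref{p:cacc}.\qed

\section{Proof of Theorem \ref{t:nondeg}}\label{S:nondeg}

We may assume $B=B_{0,1}$. Then $W=N(g,1+a)$, $\hat\xi=Z$, $\cN=0$, and $\cT_\xi=0$ for all $\xi$. The cut-off argument of Proposition \ref{p:ext}(a) gives
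\begin{equation}\label{lin}
U^{(1)}(g,a):=I^{-1}\int\phi B_{g,a}^p=I^{-1}\int pB^{p-1}\phi\,B_{g,a},\qquad\phi=(pB^{p-1}\phi)*K .
\end{equation}
The second identity implies the first, and it is all we shall use about $\phi$ besides the bound for $\phi/B$.

The function $U^{(1)}$ solves \eqref{ext}, and $U^{(1)}/U$ is bounded. Let $U_\varepsilon=U+\varepsilon U^{(1)}$, and let a superscript $(1)$ denote the derivative at $\varepsilon=0$. The proof of Proposition \ref{p:ext}(c) applies to the linear equation \eqref{lin} on every unit ball. It gives
\[
V^{(1)}=c_1\phi-c_2a^spB^{p-1}\phi+O(Va).
\]
By \eqref{F} we also have $W\p_WF(W,a)=-\alpha(c_1B-c_2a^spB^p)+O(Va)$. Dividing, we get
\[
W^{(1)}/W=-\phi/(\alpha B)+O(a),\qquad0<a\le1,
\]
uniformly on $\bG$, and this persists under $X_i$ and $a\p_a$. For $a\ge1$ we differentiate \eqref{lin}. Thus $W^{(1)}$, $X_iW^{(1)}$ and $\p_bW^{(1)}$ are $O(W)$ on $\bS$. Consequently $|\hat\xi^{(1)}|_*^2+(e^{(1)})^2=O(W^{C_0})$, where $C_0$ is an absolute constant.

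On a compact subset of $\bS\setminus\{(0,1)\}$, the function $U_\varepsilon$ satisfies \eqref{ext} and \eqref{apriori} for small $\varepsilon$. So \eqref{divJ} and \eqref{sizeJ} hold for the field $\cJ_\varepsilon$ built from $U_\varepsilon$ with $\xi_0=Z$. Every term of $\cJ_\varepsilon$ contains two factors which vanish at $\varepsilon=0$. Hence $\varepsilon^{-2}\cJ_\varepsilon$ converges locally in $C^1$ to a field $\cJ^{(2)}$, and $\varepsilon^{-2}\cN_\varepsilon$ converges to a function $\cN^{(2)}$. These limits are smooth on all of $\bS$, because all the functions of $\Phi$ involved are analytic at $\Phi=1$. They satisfy
\[
\dv\cJ^{(2)}\ge c\,w\,\cN^{(2)},\qquad|\cJ^{(2)}|\le C_\bG w\big(|\hat\xi^{(1)}|_*+|e^{(1)}|\big)\sqrt{\cN^{(2)}} .
\]
By the expansion of $W^{(1)}$, the coefficient of $\p_a$ in $\cJ^{(2)}$ is again $O(a^{1-\mu-s})$. We integrate as before, with a cut-off at scale $r$. Since $w\le C_\bG a^{-s}W^{-2\alpha-1}$, we obtain
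\[
\int_{\{W\le r^4\}}w\,\cN^{(2)}=O\big(r^{4C_0-4\alpha-4}\big).
\]
We may assume $m_0(s)$ so large that $\alpha\ge C_0$. Then $\cN^{(2)}=0$. So $e^{(1)}=0$ and $\mathbf c^{(1)}$ is constant, and $\kappa^{(1)}=0$ by \eqref{kappa}. Thus $W^{(1)}$ is a variation of $W^{\mathbf c}$ in the parameters $g_0$ and $P$ alone. Letting $a\to0$ proves the theorem.\qed

\section{Proof of Theorem \ref{t:main}}\label{S:main}

By Proposition \ref{p:ext}(c) and \eqref{tail}, a locally bounded sequence of solutions with $u_j(0)=1$ has a subsequence which converges locally uniformly to a solution. The extensions then converge in $C^\infty_{\rm loc}(\bS)$.

\subsection{The bubbles are isolated}
The use of the convex remainder in the next lemma is taken from \cite{Li,LS}.

\begin{lemma}\label{l:isol}
If solutions $u_j$ converge locally uniformly to a bubble, then $u_j$ is a bubble for all large $j$.
\end{lemma}

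\begin{proof}
Suppose that no $u_j$ is a bubble, and let the limit be $B=B_{0,1}$. The extension of $B$ has a nondegenerate maximum at $(0,1)$. After translations and dilations which tend to the identity, we may assume $dU_j(0,1)=0$.

Let $d\fm=I^{-1}B^{p+1}dh$ and $\mathsf Pf=B^{-1}\big((B^pf)*K\big)$. With respect to $\fm$, the operator $\mathsf P$ has a positive symmetric kernel $\mathsf k$, and $\mathsf P1=1$. As $h\to\infty$ we have $B(h)/K(h)\to\int B^p$. So $\mathsf k(\cdot,h)$ converges pointwise to the probability density $I/(B\int B^p)$. By Scheff\'e's lemma, $h\mapsto\mathsf k(\cdot,h)$ is continuous from $\bG\cup\{\infty\}$ to $L^1(\fm)$. Hence $\mathsf P$ is compact on $L^1(\fm)$. By the Fredholm alternative, the kernels of $1-p\mathsf P$ in $L^1(\fm)$ and in $L^\infty$ have the same finite dimension, so they coincide. By Section \ref{S:nondeg}, this kernel is the space $\mathcal K$ spanned by the derivatives of $\log B_{g,a}$ at $(g,a)=(0,1)$.

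Put $f_j=u_j/B-1$, $\varepsilon_j=\|f_j\|_{L^1(\fm)}>0$ and $r_j=(1+f_j)^p-1-pf_j\ge0$. Then
\[
f_j-p\mathsf Pf_j=\mathsf Pr_j .
\]
The condition $dU_j(0,1)=0$ says that $f_j\perp\mathcal K$. Pairing the equation with $1$ and with $\mathcal K$, we get $\int r_j\,d\fm\le(p-1)\varepsilon_j$ and $r_j\perp\mathcal K$.

On a compact set $r_j=o(1)|f_j|$, so the integral of $r_j$ over that set is $o(\varepsilon_j)$. The function $\p_a\log B_{0,a}|_{a=1}\in\mathcal K$ is bounded and tends to $\alpha>0$ at infinity. Since $r_j\ge0$ is orthogonal to it, $\int r_j\,d\fm=o(\varepsilon_j)$. By compactness of $\mathsf P$, a subsequence of $f_j/\varepsilon_j$ converges in $L^1(\fm)$. The limit is a nonzero element of $\mathcal K$ which is orthogonal to $\mathcal K$. This is a contradiction.
\end{proof}

\subsection{Quantization of the defect}
For a Borel set $\mathcal O\subset\bG$ let $\fM(\mathcal O)=\int_{\mathcal O\times(0,\infty)}w\,\cN$. Under the rescaling $u\mapsto r^{2\alpha}u(rz,r^2t)$, the measure with density $w$ and the functions $R$ and $e$ are invariant. The measure $\fM$ scales like the inverse square of a length.

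By \eqref{sizes} we have $|\hat\xi|_*\le CR$ and $R+|e|\le C\Phi$. Also $\Xi\Phi^2=\sg\Psi^2\Phi\le\alpha$. Hence
\begin{equation}\label{top}
\int_{\bB(g,r)\times(r^2/4,\,r^2)}w(R^2+e^2)\le C_\bG\qquad\text{for all }g,\ r .
\end{equation}
In the situation of Proposition \ref{p:ext}(c), with $A=1$, we have $R+|e|\le C_\bG W$ and $wW^2\le C_\bG a^{-s}$. Hence
\begin{equation}\label{box}
\int_{\bB(g,r)\times(0,r^2)}w(R^2+e^2)\le C_\bG\qquad\text{if }u\le r^{-2\alpha}\text{ in }\bB(g,2r).
\end{equation}
Apply Proposition \ref{p:cacc} with $\xi_0=0$ and cut-offs supported where $a$ is comparable to $4^ir^2$, $i\ge0$. By \eqref{top}, the part of $\fM(\bB(g,r))$ which comes from $a>r^2$ is at most $C_\bG r^{-2}$. One more application of the proposition gives
\begin{equation}\label{M}
r^2\fM(\bB(g,r))\le C_\bG+C_\bG\int_{\bB(g,2r)\times(0,4r^2)}w(R^2+e^2).
\end{equation}
In particular $\fM$ is locally finite.

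\begin{lemma}\label{l:quant}
There is $A\ge1$, depending on $\bG$ and $s$, with the following property. If a solution $u$ is not a bubble and $u(g)\ge r^{-2\alpha}$, then $\fM(\bB(g,Ar))\ge A^{-1}r^{-2}$.
\end{lemma}

\begin{proof}
If not, after rescaling there are solutions $u_j$, none of them a bubble, with $u_j(0)\ge1$ and $\fM_j(\bB(0,2j))\to0$. Let $g_j$ maximize $(2j-|g|)u_j(g)^{1/2\alpha}$ over $\bB(0,2j)$, and put $r_j=u_j(g_j)^{-1/2\alpha}$. Then $2j-|g_j|\ge2jr_j$. So $r_j\le1$, and $u_j\le2^{2\alpha}u_j(g_j)$ in $\bB(g_j,jr_j)$.

Rescale about $g_j$ by the factor $r_j$. The new solutions equal $1$ at $0$ and are locally uniformly bounded. Their measures $\fM$ give mass $o(1)$ to $\bB(0,1)$. A subsequence converges to a solution with $\cN=0$ on $\bB(0,1)\times(0,\infty)$. This solution is a bubble, contrary to Lemma \ref{l:isol}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{t:main}}
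Suppose that the solution $u$ is not a bubble. Fix a ball $\bB(g,r)$. For $i\ge0$ let $r_i=2^{1-i}r$, and choose a maximal $r_i$-separated subset of $\bB(g,2r)$. Call one of its points $h$ \emph{active} if $u>r_i^{-2\alpha}$ somewhere in $\bB(h,2r_i)$. Let $n_i$ be the number of active points. Since $u$ is locally bounded, $n_i=0$ for large $i$.

We estimate the integral in \eqref{M} by a stopping argument, starting with the boxes $\bB(h,r_0)\times(0,r_0^2)$. If $h$ is not active, its box is handled by \eqref{box}. If $h$ is active, the upper part of its box is handled by \eqref{top}. The part of the domain of integration lying in the rest of the box is covered by at most $C_\bG$ boxes of the next generation. Thus
\[
r^2\fM(\bB(g,r))\le C_\bG\Big(1+\sum_in_i\Big).
\]
Clearly $n_i\le C_\bG2^{iQ}$. By Lemma \ref{l:quant} and bounded overlap, we also have $n_i\le C_\bG r_i^2\,\fM(\bB(g,A'r))$, where $A'=2A+6$. We use the first bound for small $i$ and the second for large $i$. For every $\varepsilon>0$ and every ball, this gives
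\begin{equation}\label{absorb}
r^2\fM(\bB(g,r))\le C_{\bG,\varepsilon}+\varepsilon r^2\fM(\bB(g,A'r)).
\end{equation}

The last term is absorbed as in \cite{Si}. Fix $R_0$, and let $M$ be the supremum of $r^2\fM(\bB(g,r))$ over all $g,r$ with $|g|+2A'r\le R_0$. It is finite. For such $g,r$, the ball $\bB(g,A'r)$ is covered by $C_\bG$ balls of radius $r/2$ centered in it, and these satisfy the same constraint. So \eqref{absorb} gives $M\le C_{\bG,\varepsilon}+C_\bG\varepsilon M$. Choosing $\varepsilon$ small, we bound $M$ independently of $R_0$.

Hence $r^2\fM(\bB(0,r))\le C_\bG$ for all $r$. Letting $r\to\infty$ we find $\cN\equiv0$. So $u$ is a bubble after all, and this contradiction proves Theorem \ref{t:main}.\qed

\end{document}
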